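\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[style=definition,sibling=theorem]{definition}
\declaretheorem[numbered=no,style=definition]{example}
\numberwithin{equation}{section}

\begin{document}
\title{Divergence Rates of Linearizations for Maps of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

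\begin{abstract}
Douady's conjecture, now a theorem, says that the formal linearization of a rational map at a periodic point with non-Brjuno rotation number diverges. We determine how fast it diverges, for all rational maps of degree at least 2 and all transcendental meromorphic functions with finitely many singular values. The growth of the coefficients is governed by the distance to the nearest periodic points. Up to a bounded error, the exponential growth rate of the first $n$ coefficients lies between $B(n/\nu)/\nu$ and $B(n)$, where $B$ is the partial Brjuno sum and $\nu$ is the number of infinite singular orbit tails accumulating at the point. Both bounds are attained for every $\nu$, and for Julia-saturated polynomials they coincide.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Results}
Consider an analytic germ $f(z)=\lambda z+O(z^2)$, where $\lambda=e^{2\pi i\alpha}$ and the rotation number $\alpha$ is irrational. Exactly one formal power series $h(z)=z+\sum_{n\ge2}h_nz^n$ satisfies $f(h(z))=h(\lambda z)$, and $f$ is \emph{linearizable} if this series converges. The relevant arithmetic is contained in the \emph{partial Brjuno sums}
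\[
B(x)=B_\alpha(x)=\sum_{q_k\le x}\frac{\log q_{k+1}}{q_k},
\]
where $p_k/q_k$ are the convergents of $\alpha$. If $B$ is bounded, $\alpha$ is called a \emph{Brjuno number}, and then $h$ converges by results of R\"ussmann \cite{Rus} and Brjuno \cite{Brj}. For all other $\alpha$, Yoccoz \cite{Yoc} showed that $h$ diverges when $f(z)=\lambda z+z^2$.

Douady \cite{Dou} conjectured that all rational maps of degree at least 2 behave like the quadratic polynomial in this respect. Geyer \cite{Gey19} confirmed this for \emph{Julia-saturated} polynomials, which are those with exactly as many infinite critical orbit tails in the Julia set as irrationally indifferent cycles. In 2026 the conjecture was settled by Dudko, Luo and Zhang \cite{DLZ} for polynomials and by Geyer \cite{Gey26} in general; see also Okuyama \cite{Oku}. Geyer's theorem covers all maps of \emph{finite type}, meaning rational maps of degree at least 2 and transcendental meromorphic functions on $\C$ with finitely many singular (critical or asymptotic) values.

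\begin{theorem}[Dudko--Luo--Zhang, Geyer]\label{thm:known}
An irrationally indifferent periodic point of a map of finite type is linearizable only if its rotation number is a Brjuno number.
\end{theorem}

It is also shown in \cite{Gey26} that non-linearizable cycles of such maps are limits of other cycles. In this paper we find the rate at which $h$ diverges and the rate at which periodic points approach. Let $F$ be of finite type, and let $f$ be the first return map at an irrationally indifferent periodic point, placed at $0$. We define
\begin{align*}
\Lambda(n)&=\max_{1\le j\le n}\frac1j\log^+|h_{j+1}|,\\
\delta(n)&=\inf\bigl(\{1\}\cup\{|z|: z\ne0,\ f^j(z)=z\text{ for some }1\le j\le n\}\bigr).
\end{align*}
Theorem~\ref{thm:known} says that $\Lambda$ is unbounded whenever $B$ is. Our main result is the following sharp form of it.

\begin{restatable*}{theorem}{MainTheorem}\label{thm:main}
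Let $F$ be a map of finite type with an irrationally indifferent periodic point whose rotation number is not a Brjuno number. Let $\nu$ be the number of infinite singular orbit tails of $F$ which accumulate at this point. Then $\nu\ge1$, and there is a constant $C$ such that for all $n\ge1$
\begin{enumerate}
\item $\Lambda(n)-C\le\log(1/\delta(n))\le\Lambda(\nu n)+C$,
\item $\frac1\nu B(n)-C\le\log(1/\delta(n))\le B(n)+C$,
\item $\frac1\nu B(n/\nu)-C\le\Lambda(n)\le B(n)+C$.
\end{enumerate}
\end{restatable*}

Following \cite{Gey19}, two singular values have the same \emph{tail} if their forward orbits meet, and the tail is \emph{infinite} if these orbits are infinite sets. Thus $\nu\le2d-2$ for rational maps and $\nu\le d-1$ for polynomials of degree $d$, whatever the period. For every $\nu$, each bound in (2) and (3) is attained up to an additive constant, and the factor $\nu$ in (1) cannot be lowered. The proof does not use Theorem~\ref{thm:known}.

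For the polynomials studied in \cite{Gey19} the bounds coincide, so the linearization diverges as fast as the rotation number allows for any germ.

\begin{restatable*}{corollary}{SaturatedCorollary}\label{cor:saturated}
At every irrationally indifferent periodic point of a Julia-saturated polynomial,
\[
\Lambda(n)=B(n)+O(1)\quad\text{and}\quad\log(1/\delta(n))=B(n)+O(1).
\]
The same holds for all maps $z^d+c$, $d\ge2$, and $e^z+c$.
\end{restatable*}

The series $h$ is \emph{Gevrey of order $s$} if $|h_n|\le C^n(n!)^s$ for some $C$ and all $n$. For maps of finite type this property has a dynamical meaning.

\begin{restatable*}{corollary}{GevreyCorollary}\label{cor:gevrey}
Under the hypotheses of Theorem~\ref{thm:main}, $h$ is Gevrey of order $s>0$ if and only if $\inf_n n^s\delta(n)>0$. In this case $B(n)\le\nu s\log n+O(1)$. Moreover, $h$ is Gevrey of some order if and only if $B(n)=O(\log n)$.
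\end{restatable*}

The upper bound in (3) holds for all germs and is due to Carletti and Marmi \cite{CM}, using a lemma of Davie \cite{Dav}. They asked whether the resulting arithmetic conditions are optimal. For the fixed point of $\lambda z+z^2$, statement (2) goes back to Buff and Ch\'eritat \cite{BC06}. For Siegel disks of polynomials of degree $d$, a size estimate with the factor $1/(d-1)$ is conjectured in \cite{BC11}. Nothing like the first inequality in (1) holds for general germs, since P\'erez-Marco \cite{PM} constructed non-linearizable germs without small cycles.

The paper is organized as follows. Section~\ref{sec:background} fixes notation and collects local estimates. In Section~\ref{sec:identity} we study the region where $f^{q_k}$ is close to the identity. Two ideas used there also underlie \cite{Gey26}: the iterate is injective on this region, and the complement of its singular values has hyperbolic area $O(q_k)$. Section~\ref{sec:disks} finds in this region a disk on which $f$ is almost a rotation, and annuli on which $f^{q_k}$ looks like a parabolic map with $mq_k$ petals. The central step is Proposition~\ref{prop:petals}, a finite-time version of Fatou's theorem on parabolic basins, which gives $m\le\nu$. In Section~\ref{sec:rates} we prove the main theorem by comparing successive disks and summing their losses of radius, a scheme familiar from \cite{BC06,Gey26,Oku}. Section~\ref{sec:examples} contains the corollaries and the examples showing sharpness.

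\section{Background and Notation}\label{sec:background}
We use \cite{Mil} for complex dynamics and \cite{Dur} for univalent functions. We write $D(z,r)$ for Euclidean disks, $\D_r=D(0,r)$ and $\D=\D_1$. By \emph{Koebe's theorems} we mean the one-quarter, growth and distortion theorems, including the estimate
\begin{equation}\label{eq:koebe}
\frac{1-|\zeta|}{1+|\zeta|}\le\left|\frac{\zeta H'(\zeta)}{H(\zeta)}\right|\le\frac{1+|\zeta|}{1-|\zeta|}
\end{equation}
for univalent $H:\D\to\C$ with $H(0)=0$. The Kraus--Nehari inequality says that the Schwarzian derivative of an injective meromorphic function $\psi$ on $D(a,r)$ satisfies $|\cS\psi(z)|\le6r^2/(r^2-|z-a|^2)^2$.

Until the end of Section~\ref{sec:rates} we fix $F$ and a periodic point as in Theorem~\ref{thm:main}. Its period is $\ell$, and $f=F^\ell$. The letters $c,c',C$ denote positive constants which depend only on these data and may change from line to line.

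Let $S\subset\Chat$ be the set of singular values, so that $F$ is a covering over $\Chat\setminus S$. For transcendental $F$, orbits end when they reach $\infty$. A \emph{branch} of $F^{-n}$ is a meromorphic function $\phi$ on a domain with $F^n\circ\phi=\id$. Branches are injective, and they can be continued along every path avoiding
\[
S_n=\bigcup_{0\le j<n}F^j(S).
\]
We fix a set $X\subset\C$ of four points, forming two pairs such that $F$ takes the same value at both points of each pair. Any set on which $F$ or one of its iterates is injective omits at least two points of $X$.

If two series $z+\sum a_jz^{j+1}$ both satisfy $|a_j|\le A^j$ for $j\le n$, then their composition satisfies the same estimate with $2A$ in place of $A$, as one sees from the majorant $z/(1-Az)$. Hence a change of coordinate alters $\Lambda$ by a bounded amount, and the same is clearly true of $\log\delta$. We may therefore assume that the periodic point is $0$, and that
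\begin{equation}\label{eq:infinity}
f(\infty)=0\quad\text{if $F$ is rational.}
\end{equation}

Let $\|x\|$ be the distance from $x$ to $\Z$. We have $4\|x\|\le|e^{2\pi ix}-1|\le2\pi\|x\|$, and for $k\ge1$
\begin{equation}\label{eq:cf}
\frac1{2q_{k+1}}<\|q_k\alpha\|<\frac1{q_{k+1}},\qquad \|j\alpha\|>\frac1{2q_k}\quad\text{for }0<j<q_k.
\end{equation}
We call an index $k$ \emph{resonant} if $\log q_{k+1}\ge\sqrt{q_k}$. Since the $q_k$ grow at least exponentially, the other indices contribute a bounded amount to $B$. In particular there are infinitely many resonant indices.

The following two facts can be found in \cite{CM}, in the proof of Theorem~2.1 and in Appendix~B.

\begin{theorem}[Davie, Carletti--Marmi]\label{thm:davie}
\leavevmode
\begin{enumerate}
\item Every analytic germ with rotation number $\alpha$ satisfies $\Lambda(n)\le B(n)+O(1)$.
\item For every $j$ there is a superadditive function $N_j$ on the nonnegative integers with $0\le N_j(n)\le2n/q_j$, such that $N_j(n)\ge N_j(n-1)+1$ whenever $n\ge1$ and $\|n\alpha\|\le1/(8q_j)$.
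\end{enumerate}
\end{theorem}

Since $B(q_k-1)\le\log q_k\sum_j1/q_j$, the first part gives, for large $k$,
\begin{equation}\label{eq:poly}
e^{-\Lambda(q_k-1)}\ge q_k^{-C}.
\end{equation}
Let $h^{[n]}$ be the Taylor polynomial of $h$ of degree $n+1$. On the disk of radius $e^{-\Lambda(n)}/10$ about $0$ its derivative differs from $1$ by at most $\sum_{j\ge1}(j+1)10^{-j}<1/4$, so it is univalent there.

\begin{lemma}\label{lem:local}
Let $q=q_k$ be large and $\rho=e^{-\Lambda(q-1)}$. Then $\delta(q-1)\ge c\rho$. Furthermore, $f^q$ is univalent on $\D_{c\rho}$ and satisfies $|f^q(z)-z|\le2(|\lambda^q-1|+e^{-q/2})|z|$ there.
\end{lemma}
\begin{proof}
For small $c'$ the map $f_*=(h^{[q-1]})^{-1}\circ f\circ h^{[q-1]}$ is holomorphic and bounded by $\rho$ on $\D_{4c'\rho}$, and $f_*(z)=\lambda z+O(z^{q+1})$. By the Schwarz lemma, $|f_*(z)-\lambda z|\le C2^{-q}|z|$ on $\D_{2c'\rho}$. Hence
\[
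|f_*^j(z)-\lambda^jz|\le e^{-q/2}|z|\quad\text{for }|z|<c'\rho,\ j\le q.
\]
For $0<j<q$ we have $|\lambda^j-1|\ge2/q$, so $f_*^j$ has no fixed point other than $0$ in this disk. The case $j=q$ gives the estimate for $f^q$, and Cauchy's estimate then gives univalence on a smaller disk.
\end{proof}

\section{Iterates Close to the Identity}\label{sec:identity}
From now on $k$ is a sufficiently large resonant index, and we abbreviate
\[
q=q_k,\qquad L=\log q,\qquad g=f^q,\qquad\omega=e^{2\pi ip_k/q_k}.
\]
A quantity is \emph{negligible} if it is $O(q^{-A})$ for every $A$, uniformly in all other variables. Examples are $\lambda-\omega$ and $e^{-cL^2}$. We measure the distance from $g$ to the identity on the scale at which $g$ is univalent.

\begin{definition}
For $z\in\C$ let $R(z)\ge0$ be the largest radius such that $g$ is defined, holomorphic and injective on $D(z,R(z))$, and let $\Delta_z=D(z,R(z)/2)$. For $t>0$ let $\Omega_t$ be the component containing $0$ of the open set
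\[
\{z: R(z)>0,\ |g(z)-z|<e^{-t}R(z)\}.
\]
\end{definition}

The function $R$ is $1$-Lipschitz, and $R(0)\le C$ by the choice of $X$. Lemma~\ref{lem:local} and \eqref{eq:poly} show that
\begin{equation}\label{eq:R0}
R(0)\ge ce^{-\Lambda(q-1)}\ge q^{-C}.
\end{equation}

\begin{lemma}\label{lem:omega}
There are absolute constants $\theta\in(0,1/2)$ and $t_0$ such that the following hold for $t_0\le t\le L^3$.
\begin{enumerate}
\item $\Delta_0\subset\Omega_t$, and $g$ is injective on $\Omega_t$.
\item If $z\in\Omega_t$, then $|g-\id|\le e^{-2\theta t}R(z)$ on $\Delta_z$, and $\Delta_z\subset\Omega_{\theta t}$.
\item $f^j(\Omega_t)\subset\Omega_{\theta t}$ for $0\le j\le e^{\theta t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Koebe's theorems, $|g-\id|\le CR(0)$ on $D(0,0.9R(0))$. By Lemma~\ref{lem:local}, $|g-\id|\le Ce^{-\sqrt q}R(0)$ on $D(0,q^{-C}R(0))$. The three circles theorem gives $|g-\id|\le Ce^{-c\sqrt q/L}R(0)$ on $\Delta_0$, so $\Delta_0\subset\Omega_{L^3}$. If $z,z'\in\Omega_t$ have the same image and $R(z')\le R(z)$, then $|z-z'|<2e^{-t}R(z)<R(z)$, so $z=z'$.

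(2) Write $R=R(z)$. If $\Omega_t$ were contained in $D(z,R/10)$, we would have $R(0)\ge0.9R$, and $\Delta_0$ would not fit into this disk. So there is a path in $\Omega_t\cap\overline{D(z,R/10)}$ from $z$ to the boundary circle. On this path $|g-\id|\le2e^{-t}R$. The growth theorem, applied to its endpoints, bounds $|g'(z)|$ by an absolute constant. Hence $|g-\id|/R$ has an absolute bound on $D(z,0.9R)$. By Beurling's projection theorem, the harmonic measure of the path in this disk has an absolute positive lower bound on $\Delta_z$, which we call $3\theta$. For large $t_0$ the two constants theorem gives the first claim. The second follows because $R(x)\ge R/2$ for $x\in\Delta_z$.

(3) Let $z\in\Omega_t$, $R=R(z)$, and $j=aq+i$ with $0\le i<q$. By (2), the point $z'=g^a(z)$ lies in $D(z,R/10)$. The map $f^i$ is injective on $\Delta_z$ because $g$ is. It has no pole there. Indeed, at a pole $x$ we would have $g(x)=0$ by \eqref{eq:infinity}, hence $|x|<R/2$ and $0\in D(z,R)$, and injectivity would force $x=0$.

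Since $g\circ f^i=f^i\circ g$, the map $g$ is univalent on $f^i(D(z,R/3))$. At $y=f^j(z)=f^i(z')$ Koebe's theorems give
\[
R(y)\ge c|(f^i)'(z)|R,\qquad|g(y)-y|\le C|(f^i)'(z)|e^{-2\theta t}R,
\]
with absolute constants. So $|g(y)-y|<e^{-\theta t}R(y)$ if $t_0$ is large. As $f^j(\Omega_t)$ is connected and contains $0$, the claim follows.
\end{proof}

The next lemma will show that a branch of $g^{-1}$ close to the identity cannot have an isolated cluster of singularities. Fix $\eps_0\in(0,1)$ smaller than the chordal distance between any two points of $S\cup X$, and call a set \emph{small} if its chordal diameter is less than $\eps_0$. There is $m_0$ such that every annulus in $\Chat$ of modulus at least $m_0$ has a small complementary component \cite[I.6]{LV}.

\begin{lemma}\label{lem:annulus}
Let $A$ be an annulus of modulus at least $m_0$, and let $E$ be a small component of its complement. Then every branch of $F^{-n}$ on $A$ extends to a branch on $A\cup E$.
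\end{lemma}
\begin{proof}
Let $\phi$ be a branch of $F^{-1}$ on $A$. Choose $e\in E$ and a Jordan domain $G$ with $E\subset G\subset A\cup E$ and $G\cap S\subset\{e\}$. The map $F$ is a covering over $G\setminus\{e\}$, and $G\setminus E$ carries the fundamental group of this punctured disk. So $\phi$ extends to $G\setminus\{e\}$. Being injective, it extends meromorphically to $e$. If $F$ is transcendental, then $\phi(e)\ne\infty$, because $F$ has no limit at $\infty$. This proves the case $n=1$.

The annulus $\phi(A)$ has the same modulus as $A$. Its complementary component $\Chat\setminus\phi(A\cup E)$ contains two points of $X$, so the other component $\phi(E)$ is small. The general case follows by induction.
\end{proof}

\begin{lemma}\label{lem:area}
If $t_0$ is chosen large enough, then $W=\Omega_{t_0}$ satisfies $\int_WR^{-2}\,dA\le Cq$.
\end{lemma}
\begin{proof}
Let $V=\{0\}\cup(S_{\ell q}\cap\C)$, so that $\#V\le Cq$. By \eqref{eq:infinity}, branches of $g^{-1}$ continue without poles along all paths in $\C\setminus V$.

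Let $z\in W\setminus V$ and $R=R(z)$. By Lemma~\ref{lem:omega}(2) and Rouch\'e's theorem there is a branch $\phi$ of $g^{-1}$ on $D(z,R/3)$ with $|\phi-\id|\le e^{-2\theta t_0}R$. Let $D(z,s)$ be the largest disk to which it extends as a holomorphic branch. The image of this disk contains $D(\phi(z),s/8)$, so $R/3\le s\le16R$. There is a point $a\in V$ with $|a-z|=s$ across which $\phi$ does not extend as a holomorphic branch.

Fix $K\ge2$ such that $A=\{w:s/K<|w-a|<Ks\}$ has modulus at least $m_0$. We claim that $A$ meets $V$. Suppose not, and continue $\phi$ from $z$ around the circle $\Gamma=\{|w-a|=s\}$. The continuations are univalent on the disks $D(w,s/2)$, $w\in\Gamma$. If one of them is within $\eps s$ of the identity on $D(w,s/50)$, with $\eps\le1$, then it is within $C\eps^cs$ of the identity on $D(w,s/4)$, by Koebe's theorems and the three circles theorem. The constants are absolute, and 100 such steps take us around $\Gamma$. So for large $t_0$ we have $|\phi-\id|<s/100$ along $\Gamma$. As $g$ is injective on $D(z,R)$, we return to the original germ. Thus $\phi$ is single-valued on $A$, and $\phi(\Gamma)$ is positively oriented.

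By Lemma~\ref{lem:annulus}, $\phi$ extends over a small complementary component $E$ of $A$. If $E$ is the inner one, then $\phi$ maps the inside of $\Gamma$ onto the inside of $\phi(\Gamma)$, contrary to the choice of $a$. If $E$ is the outer one, then $\phi$ maps the outside of $\Gamma$ onto the outside of $\phi(\Gamma)$, so $\phi(w)=\infty$ for some $w\in E$. Then $F$ is rational and $w=g(\infty)=0$. But a small set cannot contain both $0$ and $\infty$. This proves the claim.

Choose $a'\in A\cap V$. The hyperbolic density of $\C\setminus V$ at $z$ is at least that of $\C\setminus\{a,a'\}$, which is at least $c/R$. The lemma follows, since $\C\setminus V$ has hyperbolic area $2\pi(\#V-1)$.
\end{proof}

For a domain $G\subset W$, let $\widehat G$ be the union of $G$ and all Jordan domains $J\subset W$ with $\partial J\subset G$.

\begin{lemma}\label{lem:holes}
Let $t=\theta L^2$ and let $G\subset\Omega_t$ be a domain. Then $\widehat G\subset\Omega_{t-1}$, and $\Chat\setminus\widehat G$ has at most $Cq/\log L$ components.
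\end{lemma}
\begin{proof}
Let $d(z)=\dist(z,\partial W)$. By Lemma~\ref{lem:omega} we have $d\le R$ on $W$ and $d\ge R/2$ on $\Omega_t$. The function $\log(|g-\id|/d)$ is subharmonic on $W$, so $|g-\id|\le2e^{-t}d\le2e^{-t}R$ on each of the Jordan domains $J$. This gives the first claim.

Next we observe that $\overline{\Omega_s}\subset\Omega_{\theta s}$ for $t_0/\theta\le s\le L^3$, with the closure taken in $\Chat$. Indeed, by Lemma~\ref{lem:area} a maximal disjoint family of disks $D(z_i,R(z_i)/10)$ with $z_i\in\Omega_s$ is finite. Since $R$ is $1$-Lipschitz, the disks $D(z_i,R(z_i)/4)$ cover $\Omega_s$, and their closures lie in $\Omega_{\theta s}$.

A component of $\Chat\setminus G$ which lies in $W$ is a non-separating continuum. It can be surrounded by a Jordan curve in $G$ arbitrarily close to it, so it belongs to $\widehat G$. Hence it suffices to count the components $K$ of $\Chat\setminus G$ which do not lie in $W$.

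Such a $K$ meets $\overline G\subset\Omega_{\theta t}$. So for each $i\ge0$ with $\theta^{3i+3}t\ge t_0$, it contains a point $z\in\partial\Omega_s$, where $s=\theta^{3i+1}t$. The disk $D(z,R(z)/4)$ lies in $\Omega_{\theta^2s}$. It contains no point $x\in\Omega_{s/\theta}$, since otherwise $z\in\Delta_x\subset\Omega_s$. Therefore the disks obtained for different $i$ are disjoint from each other and from $G$, and so they lie in $K\cap W$. This shows that $\int_{K\cap W}R^{-2}\,dA\ge c\log L$, and Lemma~\ref{lem:area} finishes the proof.
\end{proof}

\section{Approximate Siegel Disks}\label{sec:disks}
We now construct a disk on which $f$ is a rotation up to a negligible error. Any sufficiently small disk has this property. The point is to find one so large that the displacement of $g$ becomes much bigger than $|\lambda^q-1|$.

\begin{proposition}\label{prop:disk}
There are a univalent map $H:\D\to W$ with $H(0)=0$ and $H'(0)=r>0$, and a holomorphic function $\tilde f$ on $\D_{1+q^{-3}}$ with $H\circ\tilde f=f\circ H$ near $0$, such that
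\begin{enumerate}
\item $ce^{-\Lambda(q-1)}\le r\le C$,
\item $\tilde f(\zeta)/\zeta-\lambda$ is negligible,
\item $|\tilde f^q(\zeta)-\zeta|\ge e^{-CL^2}$ at some point with $|\zeta|\le e^{-c/q}$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\sc Step 1: An almost invariant domain.} Let $N=\lfloor e^{\theta L^2}\rfloor$. For $n\le N$ the domains $G_n=\bigcup_{j\le n}f^j(\Omega_{L^2})$ lie in $\Omega_{\theta L^2}$. Put $U_n=\widehat{G_n}$. By Lemmas~\ref{lem:holes} and \ref{lem:omega}, $f$ maps $U_n$ univalently into $W$. It follows that $U_n\cup f(U_n)\subset U_{n+1}$.

Let $H_n:\D\to U_n$ be the universal covering with $H_n(0)=0$ and $H_n'(0)>0$. The numbers $H_n'(0)$ increase with $n$. They are at least $R(0)/2$, and they are at most $C$ because $W$ omits two points of $X$. By \eqref{eq:R0} there is $n<N$ with $H_n'(0)\ge(1-\tau)H_{n+1}'(0)$, where $\tau=CL/N$ is negligible. Write $U=U_{n+1}$ and $\hat H=H_{n+1}$.

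Lift $H_n$ and $f\circ H_n$ through $\hat H$ to self-maps $\iota$ and $\Phi$ of $\D$ fixing $0$. Then $\iota'(0)\ge1-\tau$ and $\Phi'(0)=\lambda\iota'(0)$. By the Schwarz--Pick lemma, both maps satisfy $|u(\zeta)/\zeta-u'(0)|\le2\tau/(1-|\zeta|)$. So $\hat f=\Phi\circ\iota^{-1}$ is defined on $\D_{1-q^{-5}}$, where $\hat f(\zeta)/\zeta-\lambda$ is negligible and $\hat H\circ\hat f=f\circ\hat H$. By Cauchy's estimate, $\hat f$ is injective on $\D_{1-q^{-3}}$.

{\sc Step 2: $\hat H$ is injective on $\D_{1-q^{-2}}$.} Let $P$ be the open Dirichlet polygon centered at $0$ for the deck group of $\hat H$. It is convex, $\hat H$ is injective on it, and it has finitely many sides because the group is finitely generated \cite[Chapters 9 and 10]{Bea}.

We first bound the number of sides. Let $\kappa\le Cq/\log L$ be the number of components of $\Chat\setminus U$. Adding one point for each of them turns $U$ into a sphere. The sides of $P$ are identified in pairs, and together with the added points they form a graph in this sphere. The complement of the graph is the connected set $\hat H(P)$, so the graph has no cycles. All vertices other than the added points have valence at least 3, so there are fewer than $2\kappa$ edges. Hence $P$ has fewer than $4\kappa<q/2$ sides.

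Let $\D_s$ be the largest disk about $0$ in $P$, and suppose that $s<1-q^{-2}$. Then there are two distinct points $a,a'\in\partial P$ of modulus $s$ with $\hat H(a)=\hat H(a')$. For $0\le j<q$ the points $\hat f^j(a)$ and $\hat f^j(a')$ are distinct and have the same image, so one of them is not in $P$. We may assume that $\hat f^j(a)\notin P$ for at least $q/2$ values of $j$. For these $j$, the segment $[0,\hat f^j(a)]$ meets $\partial P$ at a point $y_j$, and $y_j/(\omega^ja)-1$ is negligible.

The Euclidean midpoint of two such points $y_i,y_j$ lies in $\D_s$. The hyperbolic geodesic between them runs in the Euclidean triangle with vertices $0,y_i,y_j$, so it also enters $\D_s$. Thus no two of these points lie on the same side of $P$, contradicting the bound on the number of sides.

{\sc Step 3: The displacement of $g$.} Let $\Omega=\Omega_{L^2/\theta}$. For $z\in\Omega$ we have $\Delta_z\subset\Omega_{L^2}\subset U$, so the hyperbolic density of $U$ at $z$ is at most $4/R(z)$. By Lemma~\ref{lem:area}, the hyperbolic area of $\Omega$ in $U$ is at most $Cq$. For small fixed $c$, the disk $|\zeta|<e^{-2c/q}$ has larger hyperbolic area than this, and it is mapped injectively by Step 2. So it contains a point $\zeta$ with $z=\hat H(\zeta)\in\partial\Omega$. Then $|g(z)-z|=e^{-L^2/\theta}R(z)$.

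Since $g$ is univalent on $U$ and $\hat H$ is univalent on $D(\zeta,c/q)$, Koebe's theorems give
\[
R(z)\ge\frac c{4q}|\hat H'(\zeta)|,\qquad|g(z)-z|\le2|\hat H'(\zeta)|\,|\hat f^q(\zeta)-\zeta|.
\]
Hence $|\hat f^q(\zeta)-\zeta|\ge e^{-CL^2}$. We now set $H(\zeta)=\hat H((1-q^{-2})\zeta)$ and let $\tilde f$ be the corresponding rescaling of $\hat f$. Property (1) follows from \eqref{eq:R0}.
\end{proof}

By (2), the iterates $\tilde f^j$ with $j\le q$ are defined on $\D$, and $\tilde f^j(\zeta)/\zeta-\omega^j$ and $\tilde f'-\omega$ are negligible there. The relation $H\circ\tilde f^j=f^j\circ H$ holds on $\D_{1-q^{-2}}$. We write $\tilde g=\tilde f^q$ and
\[
b(\zeta)=\frac{\tilde g(\zeta)}\zeta-1=\sum_{j\ge0}b_j\zeta^j,\qquad b_0=\lambda^q-1.
\]
The function $b$ and its coefficients are negligible. We parametrize radii by $|\zeta|=e^{-x/q}$ with $x>0$. As in Wiman--Valiron theory, we consider the maximal term
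\[
\mu(x)=\max_j|b_j|e^{-jx/q}.
\]
The function $\log\mu$ is convex and piecewise linear, with slope $-j/q$ on an interval where the maximum is attained at $j$.

\begin{lemma}\label{lem:monomial}
For $x\ge1$ we have $\mu(x)\ge e^{-CL^2x}$, and the slopes of $\log\mu$ are integers. Every interval of length $L^4$ in $[1,\infty)$ contains an interval $[x_0-L,x_0+L]$ on which
\begin{equation}\label{eq:monomial}
b(\zeta)=b_M\zeta^M(1+O(1/q)),\qquad|b_M\zeta^M|=\mu(x),
\end{equation}
where $M=mq$ for an integer $0\le m\le CL^2$.
\end{lemma}
\begin{proof}
We may assume $c\le1$ in Proposition~\ref{prop:disk}(3), which gives
\[
e^{-CL^2}\le\sum_j|b_j|e^{-jc/q}\le Cq\,\mu(c/2).
\]
As $|b_j|\le1$, the indices attaining the maximum at $c/2$ are at most $CqL^2$. By convexity, the slope of $\log\mu$ is at least $-CL^2$ on $[c/2,\infty)$. This proves the lower bound for $\mu$, and shows that $\mu(x-L^{-2})\le C\mu(x)$ for $x\ge1$.

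Fix $x\ge1$ and let $v(\zeta)=\zeta b(\zeta)$. Summing the series, we obtain $|v'|\le q^3\mu(x)$ on the disk $|\zeta|\le(1+q^{-2})e^{-x/q}$. Since $\tilde f$ and $\tilde g$ commute,
\[
v(\tilde f(\zeta))=\tilde f(\zeta+v(\zeta))-\tilde f(\zeta).
\]
On the circle $|\zeta|=e^{-x/q}$, the left side equals $v(\omega\zeta)$ and the right side equals $\omega v(\zeta)$, both up to a negligible multiple of $|\zeta|\mu(x)$. So $b(\omega\zeta)-b(\zeta)$ is a negligible multiple of $\mu(x)$. Averaging over the powers of $\omega$ shows the same for
\[
b(\zeta)-\sum_{m\ge0}b_{mq}\zeta^{mq}.
\]
By Cauchy's estimate, the maximum defining $\mu(x)$ is attained only at multiples of $q$. Thus the slopes are integers, and there are at most $CL^2$ of them.

It follows that an interval of length $L^4$ contains one of length $4L$ on which the slope is a constant $-m$. For $x$ in its middle half, comparing terms at $x\pm L$ gives $|b_{m'q}|e^{-m'x}\le q^{-|m'-m|}\mu(x)$ for all $m'$. This implies \eqref{eq:monomial}.
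\end{proof}

The domain $H(\D)$ may have diameter much larger than $r$. However, orbits in it spend most of their time near $0$.

\begin{lemma}\label{lem:most}
If $|\eta|\le e^{-1/q}$, then $|f^j(H(\eta))|\le Cr|\eta|$ for more than half of the indices $0\le j<q$.
\end{lemma}
\begin{proof}
By the growth theorem, $u(\zeta)=\log|4H(\zeta)/(r\zeta)|$ is a positive harmonic function on $\D$, and $u(0)=\log4$. Divide the circle $|\zeta|=|\eta|$ into $q$ equal arcs centered at the points $\omega^j\eta$. They have bounded hyperbolic diameter. By Harnack's inequality, $u(\tilde f^j(\eta))$ is at most $C$ times the mean of $u$ on the $j$-th arc. So $\sum_{j<q}u(\tilde f^j(\eta))\le Cq$, which implies the claim.
\end{proof}

\section{Petals and Singular Orbits}\label{sec:petals}
On an annulus where \eqref{eq:monomial} holds, $f$ resembles a parabolic map with $m$ cycles of petals. Each cycle of true petals attracts a singular orbit. In our setting orbits need not stay in the petals forever, but they stay long enough to give the same count.

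\begin{proposition}\label{prop:petals}
Suppose that \eqref{eq:monomial} holds with $1\le m\le CL^2$ on an interval $[x_0-L,x_0+L]\subset[L,\infty)$. Then $m\le\ell\,\#S$. Furthermore, there is $r_*>0$, independent of $k$, such that $m\le\nu$ if $r<r_*$.
\end{proposition}
\begin{proof}
{\sc Step 1: Approximate Fatou coordinates.} Let $A$ be the annulus corresponding to the given interval, and put
\[
T=\frac1{M\mu(x_0)},\qquad n=\lfloor T\rfloor,\qquad u(\zeta)=-\frac1{TMb_M\zeta^M}.
\]
Then $1/T$ is negligible and $|u|=e^{m(x-x_0)}$, so $A$ contains the region $10^{-3}<|u|<10$. In this region $Mb=-(1+o(1))/(Tu)$, and hence
\[
u\circ\tilde g=u(1+b)^{-M}=u+\frac{1+o(1)}T.
\]
Here and below, $o(1)$ tends to $0$ uniformly as $k\to\infty$.

The set $\{\re u>0\}$ consists of $M$ sectors $\Sigma_a=e^{2\pi ia/M}\Sigma_0$, $a\in\Z/M\Z$, separated by angles $\pi/M$. Let $\zeta_a$ be the inverse of $u|_{\Sigma_a}$. If $\re w>1/500$ and $|w|<2$, then
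\begin{equation}\label{eq:flow}
\tilde g^j(\zeta_a(w))=\zeta_a(w+j/T+o(1))\quad\text{for }0\le j\le2n,
\end{equation}
and $\re u$ increases strictly along this orbit. The maps $\tilde f^j$ with $j<q$ are rotations by $\omega^j$ up to negligible relative errors, and $\omega\Sigma_a=\Sigma_{a+mp_k}$. So the first $2nq$ iterates of $\zeta_a(w)$ under $\tilde f$ stay in $A$, and they visit only sectors whose index is congruent to $a$ modulo $m$.

{\sc Step 2: Every sector contains a point of a singular orbit.} Let $Q=D(1,1/2)$ and $\Psi=H\circ\zeta_a$. We claim that $\Psi(Q)$ meets $S_{\ell qn}$.

By \eqref{eq:flow}, the map $u\circ\tilde g^n\circ\zeta_a$ equals $w+1+o(1)$ on $D(0.01,0.005)$. It therefore has an inverse $\chi(w)=w-1+o(1)$ on $D(1.01,0.002)$, and $g^n\circ\Psi\circ\chi=\Psi$ there. If the claim fails, then the corresponding branch of $g^{-n}$ extends to the simply connected domain $\Psi(Q)$. So $\Psi\circ\chi$ extends to an injective meromorphic function on $Q$, and the Kraus--Nehari inequality gives $|\cS(\Psi\circ\chi)(1.01)|<25$.

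On the other hand, $\zeta_a(w)$ is a constant multiple of $w^{-1/M}$, so
\[
\cS\Psi(w)=\frac{1-M^{-2}}{2w^2}+\cS H(\zeta_a(w))\frac{\zeta_a(w)^2}{M^2w^2}.
\]
On $A$ we have $1-|\zeta|^2\ge L/q$, and hence $|\cS H|\le6q^2/L^2=o(M^2)$. It follows that $\cS(\Psi\circ\chi)(1.01)=5000+o(1)$. This contradiction proves the claim.

{\sc Step 3: Counting.} For $a=1,\dots,m$ choose $s_a\in S$ and $j_a<\ell qn$ with $y_a=F^{j_a}(s_a)\in H(\zeta_a(Q))$. By Step 1 and the injectivity of $H$,
\begin{equation}\label{eq:disjoint}
f^j(y_a)\ne f^{j'}(y_{a'})\quad\text{for }a\ne a',\ 0\le j,j'\le2nq.
\end{equation}
In particular the pairs $(s_a,\,j_a\bmod\ell)$ are distinct, so $m\le\ell\,\#S$.

The orbit of $s_a$ contains at least $n$ distinct points. For large $k$ this exceeds the length of every finite singular orbit, so the orbit is infinite. By Lemma~\ref{lem:most} it comes within $Cr$ of $0$. The finitely many infinite singular orbits which do not accumulate at $0$ have positive distance from $0$. So if $r_*$ is small and $r<r_*$, the orbit of $s_a$ accumulates at $0$.

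It remains to show that the $m$ tails are distinct. If $s_a$ and $s_{a'}$ have the same tail, with $a\ne a'$, then their orbits meet within a number of steps bounded in terms of $F$. Iterating between $\ell qn$ and $\ell qn+\ell$ further times, we get a relation
\[
f^j(y_a)=F^e(y),\qquad y=f^{j'}(y_{a'}),
\]
with $0\le j,j'\le2nq$ and $0\le e<\ell$. By \eqref{eq:disjoint}, $e\ne0$. Both $y$ and $F^e(y)$ lie in $H(A)$. So by Lemma~\ref{lem:most} there is $i<q$ such that both $f^i(y)$ and $F^e(f^i(y))$ are within $Cr$ of $0$. Since $F^e(0)\ne0$, this is impossible if $r_*$ is small.
\end{proof}

\begin{corollary}\label{cor:radius}
Let $\nu_*=\ell\,\#S$, or assume that $r<r_*$ and let $\nu_*=\nu$. Then $\nu_*\ge1$, and there is $\varrho\in(0,1)$ with the following properties.
\begin{enumerate}
\item $\log\varrho\le-\dfrac{\log q_{k+1}}{\nu_*q}+\dfrac{CL^6}q$.
\item $|b_j|\le|b_0|\varrho^{-j}$ for all $j$, with equality for some $j\in[q,\nu_*q]$.
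\item There is $\varrho'\le\min(\varrho e^{2L^4/q},e^{-1/q})$ such that $b$ has a zero in $\D_{\varrho'}$ and $|b|\ge q^4|b_0|$ on $\partial\D_{\varrho'}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:monomial} to $[L,L+L^4]$. We get $|b_M|\ge\mu(x_0)\ge e^{-CL^6}$. Since $|b_0|\le2\pi/q_{k+1}\le2\pi e^{-\sqrt q}$, we have $m\ge1$, and Proposition~\ref{prop:petals} gives $m\le\nu_*$. Therefore $\mu(x)\ge e^{-CL^6-\nu_*x}$ for all $x>0$.

Let $x_*$ be the smallest $x$ with $\mu(x)=|b_0|$, and put $\varrho=e^{-x_*/q}$. Then $\nu_*x_*\ge\log q_{k+1}-CL^6$, which is (1). In particular $x_*>3L^4$. Just to the left of $x_*$, the slope of $\log\mu$ is an integer between $-\nu_*$ and $-1$. This gives (2), and by convexity $\mu(x)\ge|b_0|e^{x_*-x}$ for $x\le x_*$.

For (3), apply Lemma~\ref{lem:monomial} to $[x_*-2L^4,x_*-L^4]$. We obtain a circle on which $b$ is a nonconstant monomial up to a factor $1+o(1)$, and on which $|b|\ge e^{L^4}|b_0|/2$. By Rouch\'e's theorem, $b$ has a zero inside this circle.
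\end{proof}

\section{Divergence Rates}\label{sec:rates}
We add the index $k$ to $H,\tilde f,r,\varrho$ when necessary, and we denote the next resonant index by $k'$. The number
\[
\sigma_k=r_k\varrho_k
\]
turns out to control both the periodic points and the coefficients between $q_k$ and $q_{k'}$. We first estimate it in terms of $\alpha$.

\begin{proposition}\label{prop:sigma}
We have $r_k\to0$ and $\nu\ge1$, and $\log(1/\sigma_k)\ge B(q_k)/\nu-C$.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:radius}(3) and \eqref{eq:koebe}, on the Jordan curve $\gamma=H_k(\partial\D_{\varrho'})$ we have
\[
|g(z)/z-1|\ge cq^3|b_0|.
\]
On the other hand, $|b_0|\ge2/q_{k+1}\ge2/q_{k'}$. So Proposition~\ref{prop:disk}(2) for the index $k'$ gives $|\tilde f_{k'}^q(\zeta)/\zeta-1|\le2|b_0|$ on $\D$. Using \eqref{eq:koebe} again, we get
\[
|g(z)/z-1|\le Cq|b_0|\quad\text{on }H_{k'}(\D_{1-1/q}).
\]
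This domain therefore misses $\gamma$, and so it lies in $H_k(\D_{\varrho'})$. The Schwarz lemma gives $(1-1/q)r_{k'}\le r_k\varrho'$, and hence
\begin{equation}\label{eq:step}
\log r_{k'}\le\log r_k-\frac{\log q_{k+1}}{\nu_*q_k}+\frac{C\log^6q_k}{q_k}.
\end{equation}
The error terms are summable, and so are the Brjuno terms with non-resonant indices. Summing \eqref{eq:step} with $\nu_*=\ell\,\#S$ shows that $r_k\to0$, because $\alpha$ is not a Brjuno number. So for all large resonant $k$ we may take $\nu_*=\nu$, and in particular $\nu\ge1$. Summing \eqref{eq:step} again and adding Corollary~\ref{cor:radius}(1) gives the estimate for $\sigma_k$.
\end{proof}

\begin{proposition}\label{prop:compare}
For large resonant $k$,
\begin{enumerate}
\item $\delta(q_k)\le C\sigma_k$,
\item $\Lambda(\nu q_k)\ge\log(1/\sigma_k)-C$,
\item $\Lambda(q_{k'}-1)\le\log(1/\sigma_k)+C$.
\end{enumerate}
\end{proposition}
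\begin{proof}
(1) Let $\eta$ be the zero of $b$ from Corollary~\ref{cor:radius}(3). Then $0<|\eta|\le2\varrho$, and $H(\eta)$ is a fixed point of $f^q$. By Lemma~\ref{lem:most}, its cycle contains a point within $Cr\varrho$ of $0$.

(2) Choose $M\in[q,\nu q]$ with $|b_M|=|b_0|\varrho^{-M}$, and let $\rho=e^{-\Lambda(M)}$. By Proposition~\ref{prop:disk}(1), $\rho\le Cr$. Since $H(\D)\supset\D_{r/4}$, the map $\psi=H^{-1}\circ h^{[M]}$ is univalent on $\D_{c\rho}$, with $\psi'(0)=1/r$. By Koebe's theorems, $\psi(\lambda^q\psi^{-1}(\zeta))$ is defined for $|\zeta|<c'\rho/r$ and differs from $\zeta$ by at most $C|b_0||\zeta|$. Its Taylor series agrees with that of $\tilde g$ up to and including degree $M+1$. Cauchy's estimate gives
\[
|b_0|\varrho^{-M}=|b_M|\le C|b_0|\left(\frac r{c'\rho}\right)^M.
\]
So $\rho\le Cr\varrho$, which implies (2).

(3) Let $\phi(\zeta)=\zeta+\sum_{n\ge2}\phi_n\zeta^n$ be the formal linearization of $\tilde f(\varrho\zeta)/\varrho$. It also linearizes $\tilde g(\varrho\zeta)/\varrho$. The nonlinear coefficients of the first map are bounded by $1/q$, and by Corollary~\ref{cor:radius}(2) those of the second are bounded by $|b_0|$. Using for each $n$ the better of the two conjugacy equations, we get
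\[
|\phi_{n+1}|\le\frac1{\eps_n}\sum_{m\ge2}\ \sum_{n_1+\dots+n_m=n+1}|\phi_{n_1}|\cdots|\phi_{n_m}|,
\]
where $\phi_1=1$ and
\[
\eps_n=\max\left(q|\lambda^n-1|,\ \frac{|\lambda^{qn}-1|}{|b_0|}\right).
\]
If $\|n\alpha\|\ge1/(4q)$, then $\eps_n\ge1$. Otherwise $\|qn\alpha\|=q\|n\alpha\|$. So for large $q$ we have in both cases
\[
\eps_n\ge\min(1,\,8q_{k+1}\|n\alpha\|).
\]

With the functions of Theorem~\ref{thm:davie}(2), put $K(n)=\sum_{k<j<k'}N_j(n)\log q_{j+1}$. This function is superadditive and nondecreasing, and $K(n)\le Cn$ because the indices $j$ are not resonant. Suppose that $0<n<q_{k'}$ and $\eps_n<1$. By \eqref{eq:cf} there is $j$ with $k<j<k'$ and $1/(8q_{j+1})<\|n\alpha\|\le1/(8q_j)$, and then $\eps_n\ge1/q_{j+1}$. Thus
\[
1/\eps_n\le e^{K(n)-K(n-1)}\quad\text{for all }0<n<q_{k'}.
\]
Let $y=\sum y_n\zeta^n$ be the convergent solution of $y=\zeta+y^2/(1-y)$ with $y(0)=0$. Since $\sum_iK(n_i-1)\le K(n-1)$ in the sum above, induction gives $|\phi_{n+1}|\le y_{n+1}e^{K(n)}\le C^n$ for $n<q_{k'}$.

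Finally, $h(\sigma_k\zeta)/\sigma_k$ is the composition of the normalized univalent map $H(\varrho\zeta)/\sigma_k$ with $\phi$. By the remark on compositions in Section~\ref{sec:background}, $|h_{n+1}|\le(C/\sigma_k)^n$ for $n<q_{k'}$.
\end{proof}

\MainTheorem
\begin{proof}
We have seen that $\nu\ge1$. As $\delta(n)>0$, it suffices to consider large $n$. Choose consecutive resonant indices with $q_k\le n<q_{k'}$. By Lemma~\ref{lem:local} and parts (3) and (1) of Proposition~\ref{prop:compare},
\[
c\sigma_k\le\delta(q_{k'}-1)\le\delta(n)\le\delta(q_k)\le C\sigma_k.
\]
So $\log(1/\delta(n))=\log(1/\sigma_k)+O(1)$. Statement (1) now follows from parts (2) and (3) of Proposition~\ref{prop:compare}, since $\Lambda$ is nondecreasing.

The lower bound in (2) follows from Proposition~\ref{prop:sigma}, because $B(n)=B(q_k)+O(1)$. For the upper bound, note that $\nu q_k<q_{k+1}$, so $B(\nu q_k)=B(q_k)$. Proposition~\ref{prop:compare}(2) and Theorem~\ref{thm:davie}(1) then give $\log(1/\sigma_k)\le B(q_k)+C$. Statement (3) is a consequence of (1) and (2).
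\end{proof}

\section{Saturated Polynomials and Examples}\label{sec:examples}
We begin with the two corollaries from the introduction.

\SaturatedCorollary
\begin{proof}
For Brjuno rotation numbers all the quantities are bounded. Otherwise the point belongs to a non-linearizable (Cremer) cycle $Z$ by Theorem~\ref{thm:main}, and it suffices to show that $\nu\le1$. This is clear for $z^d+c$ and $e^z+c$, which have only one finite singular value.

For general polynomials we use a result of Kiwi \cite[Corollary 3.4]{Kiw}, as presented in \cite[Section 6]{Gey19}. One can assign to each irrationally indifferent cycle $Z'$ an infinite critical orbit tail in the Julia set, so that different cycles receive different tails, and the tail of $Z'$ accumulates at no Cremer point outside $Z'$. Kiwi's result is for connected Julia sets. In the disconnected case it is applied, as in \cite{Gey19}, to the polynomial-like restrictions around the periodic components of the filled-in Julia set. The assigned orbit then stays in the cycle of components containing $Z'$, so the same conclusions hold.

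For a Julia-saturated polynomial, every infinite tail in the Julia set is assigned to some cycle. Hence only one of them can accumulate on $Z$. Orbits in the Fatou set do not accumulate at Cremer points, by Sullivan's theorem and the classification of periodic Fatou components. So $\nu\le1$.
\end{proof}

\GevreyCorollary
\begin{proof}
By Stirling's formula, $h$ is Gevrey of order $s$ if and only if $\Lambda(n)\le s\log n+O(1)$. The three claims now follow from the three parts of Theorem~\ref{thm:main}.
\end{proof}

To show that the theorem is sharp, we compute $\Lambda$ for polynomials with a rotational symmetry. The same polynomials serve as examples for the size of Siegel disks in \cite{BC11}.

\begin{proposition}\label{prop:example}
Let $d\ge1$ and $P(z)=\lambda z(1+z^d)$, where $\alpha$ is irrational and not a Brjuno number. Then at the origin $\nu=d$, and
\[
\Lambda(n)=\sum_{\lcm(d,q_k)\le n}\frac{\log q_{k+1}}{\lcm(d,q_k)}+O(1).
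\]
\end{proposition}
\begin{proof}
We first show that the sum equals $B_{d\alpha}(n/d)/d+O(1)$. Call a reduced fraction $p/q$ \emph{$\eps$-good} for $\alpha$ if $q^2|\alpha-p/q|<\eps$. For $\eps\le1/2$ such fractions are convergents by Legendre's theorem, and the remaining convergents satisfy $q_{k+1}\le q_k/\eps$. So up to a bounded error, $B_\alpha(x)$ is the sum of $q^{-1}\log(1/|q\alpha-p|)$ over any set of convergents with $q\le x$ which includes the $\eps$-good ones.

Multiplication by $d$ takes $p/q$ to a fraction with reduced denominator $\lcm(d,q)/d$, and changes $|q\alpha-p|$ by a factor between $1$ and $d$. The images of the $1/(2d)$-good fractions for $\alpha$ are $1/2$-good for $d\alpha$, and they include all the $1/(2d^2)$-good ones. This proves the claim. In particular, $d\alpha$ is not a Brjuno number.

The map $w=z^d$ semiconjugates $P$ to $Q(w)=\lambda^dw(1+w)^d$. The only critical point of $Q$ which can have an infinite orbit is $-1/(d+1)$. By Theorem~\ref{thm:main}, this orbit is infinite and accumulates at $0$, and $\Lambda_Q=B_{d\alpha}+O(1)$. It lifts to $d$ disjoint critical orbits of $P$, so $\nu=d$. The two linearizations are related by $(h_P(z)/z)^d=h_Q(z^d)/z^d$. Majorizing $d$-th powers and $d$-th roots gives $\Lambda_P(n)=\Lambda_Q(\lfloor n/d\rfloor)/d+O(1)$ for $n\ge d$, which completes the proof.
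\end{proof}

\begin{example}
Let all partial quotients of $\alpha$ be multiples of $d$. Then $q_k\equiv1\pmod d$ for even $k$, and $q_k\equiv0\pmod d$ for odd $k$.

If only even indices are resonant, then $\Lambda(n)=B(n/d)/d+O(1)$, and by Theorem~\ref{thm:main} also $\log(1/\delta(n))=B(n)/d+O(1)$. So the lower bounds in parts (2) and (3) of the theorem are attained. If moreover $\log q_{k+1}/q_k\to\infty$ along the resonant indices, then $\log(1/\delta(q_k))-\Lambda(dq_k-1)\to\infty$ along them. Hence $\nu n$ cannot be replaced by $\nu n-1$ in part (1).

If only odd indices are resonant, then the upper bounds in parts (2) and (3) are attained. Finally, let $\log q_{k+1}/q_k\to1$ along the resonant indices, and let the odd ones have a prescribed density among them. In this way every number in $[1/d,1]$ occurs as the limit of $\Lambda(n)/B(n)$.
\end{example}

\begin{thebibliography}{DLZ26}
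\bibitem[Bea83]{Bea} A. F. Beardon, \emph{The geometry of discrete groups}, Springer, 1983.
\bibitem[Brj71]{Brj} A. D. Brjuno, \emph{Analytic form of differential equations}, Trans. Moscow Math. Soc. \textbf{25} (1971), 131--288.
\bibitem[BC06]{BC06} X. Buff and A. Ch\'eritat, \emph{The Brjuno function continuously estimates the size of quadratic Siegel disks}, Ann. of Math. \textbf{164} (2006), 265--312.
\bibitem[BC11]{BC11} X. Buff and A. Ch\'eritat, \emph{A new proof of a conjecture of Yoccoz}, Ann. Inst. Fourier \textbf{61} (2011), 319--350.
\bibitem[CM00]{CM} T. Carletti and S. Marmi, \emph{Linearization of analytic and non-analytic germs of diffeomorphisms of $(\C,0)$}, Bull. Soc. Math. France \textbf{128} (2000), 69--85.
\bibitem[Dav94]{Dav} A. M. Davie, \emph{The critical function for the semistandard map}, Nonlinearity \textbf{7} (1994), 219--229.
\bibitem[Dou87]{Dou} A. Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque \textbf{152--153} (1987), 151--172.
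\bibitem[DLZ26]{DLZ} D. Dudko, Y. Luo, and R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.
\bibitem[Dur83]{Dur} P. L. Duren, \emph{Univalent functions}, Springer, 1983.
\bibitem[Gey19]{Gey19} L. Geyer, \emph{Linearizability of saturated polynomials}, Indiana Univ. Math. J. \textbf{68} (2019).
\bibitem[Gey26]{Gey26} L. Geyer, \emph{Brjuno optimality and small cycles for rational maps and meromorphic functions of finite type}, arXiv:2612.29380.
\bibitem[Kiw00]{Kiw} J. Kiwi, \emph{Non-accessible critical points of Cremer polynomials}, Ergodic Theory Dynam. Systems \textbf{20} (2000), 1391--1403.
\bibitem[LV73]{LV} O. Lehto and K. I. Virtanen, \emph{Quasiconformal mappings in the plane}, 2nd ed., Springer, 1973.
\bibitem[Mil06]{Mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.
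\bibitem[Oku26]{Oku} Y. Okuyama, \emph{The Brjuno terms for Siegel disks and Herman rings of rational functions}, arXiv:2612.43911.
\bibitem[PM93]{PM} R. P\'erez-Marco, \emph{Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V. I. Arnold}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 565--644.
\bibitem[R\"us67]{Rus} H. R\"ussmann, \emph{\"Uber die Iteration analytischer Funktionen}, J. Math. Mech. \textbf{17} (1967), 523--532.
\bibitem[Yoc95]{Yoc} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque \textbf{231} (1995), 3--88.
\end{thebibliography}

\end{document}
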